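# Landau damping has no uniform rate in any Sobolev space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the periodic Vlasov–Poisson equation near the Maxwellian, or near any other Gevrey-3 homogeneous equilibrium, with either sign of the interaction. In every Sobolev space, perturbations of size $\varepsilon$ can produce an electric field of size $c\varepsilon$ at any sufficiently late time. Hence no decay estimate for the field, however slow, holds uniformly on a Sobolev neighbourhood of the equilibrium. We also construct small Gevrey-3 perturbations for which the first Fourier mode of the field equals $(t\log t)^{-2}$ for all large $t$.

## 1. Introduction

### The problem

On $\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\sigma=\pm1$, consider
$$\partial_tf+v\partial_xf+E\partial_vf=0,\tag{1}$$
$$\partial_xE=\sigma(\rho-1),\qquad \rho=\int f\,dv,\qquad\int E\,dx=0.\tag{2}$$
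A *state* is a smooth function $f_0>0$ of mean density $1$ with $|f_0|+|\nabla f_0|\lesssim\langle v\rangle^{-4}$. As is classical in one dimension, each state generates a unique global classical solution. Its *profile* is $F(t,x,v)=f(t,x+tv,v)$.

We write $E_k,\rho_k$ for Fourier coefficients in $x$, and $\hat g(k,\xi)=\frac1{2\pi}\iint ge^{-ikx-i\xi v}dx\,dv$. Fix any number $\nu\ge1$ of velocity moments and set
$$\|g\|_{\mathcal G^{\lambda,\gamma}}=\sum_{j\le\nu}\big\|e^{\lambda\langle k,\xi\rangle^\gamma}\partial_\xi^j\hat g\big\|_{L^2},\qquad \|g\|_{H^s_\nu}=\sum_{j\le\nu}\big\|\langle k,\xi\rangle^s\partial_\xi^j\hat g\big\|_{L^2}.$$
Throughout, $\mu(v)\ge0$ has integral $1$ and lies in $\mathcal G^{\lambda_0,1/3}$ for some $\lambda_0>0$. The main example is the Maxwellian.

A Landau damping theorem bounds the field, uniformly over a small ball of data, by a function tending to zero. The weakest estimate of this kind in finite regularity is the following.

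> **Question.** Are there $s,\varepsilon>0$ and a function $R(t)\to0$ such that $\|E(t)\|_{L^2}\le R(t)$ for all states with $\|f_0-\mu\|_{H^s_\nu}\le\varepsilon$?

### Previous results

For Penrose-stable $\mu$, Mouhot and Villani [10] proved damping for analytic data. This was extended to $\gamma>1/3$ in [2, 6], and to $\gamma=1/3$ by Ionescu, Pausader, Wang and Widmayer [7]. For the Vlasov–HMF model, damping at a polynomial rate holds in Sobolev spaces [4].

The negative results are as follows.

- Lin and Zeng [8] found undamped waves arbitrarily close to $\mu$ in $H^s$ for $s<3/2$.
- Bedrossian [1] constructed, for $s\gg R$ and special small backgrounds, small $H^s$ data with $|E_1(t_*)|\gtrsim t_*^{R-s}$ at a large time $t_*$. He notes that this does not exclude damping at a slow rate.
- Zillinger [12] identified Gevrey-3 as a threshold for a linearized problem. He suggested in [13] that decay of the field may be more robust than scattering, and may persist at lower regularity.
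- Luo [9] obtained the strongest collisionless result so far. Near a fixed stable equilibrium there are data of size $\varepsilon$, in Gevrey-3 with radius $\varepsilon^{1/3}$, whose profile diverges in $H^{1000}$. That profile still converges in weighted $H^{18}$, so the field is $O(t^{-18})$.
- Zhao and Zi [11] proved inflation of high norms for the weakly collisional equation.

The high-regularity results concern strong norms and leave the Question open.

### New results

For small $\varepsilon>0$ we define in Section 2 a state $g_\varepsilon$ whose solution has $E\equiv0$ and which satisfies
$$\|g_\varepsilon-\mu\|_{\mathcal G^{\lambda_0,1/3}}\le C\varepsilon .$$
The positive constants $C,c,\gamma_0$ depend only on $\mu,\lambda_0,\nu$. Constants $C_\varepsilon$ may also depend on $\varepsilon$.

**Theorem 1.** *For every small $\varepsilon$ and every sufficiently large $t_*$ there is a state $f_0$ such that*
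$$\|f_0-g_\varepsilon\|_{\mathcal G^{1,\gamma_0}}\le \exp(-t_*^{\gamma_0}),\qquad \max_{t_*\le t\le t_*+3}\|E(t)\|_{L^2}\ge c\varepsilon .$$

Consequently, for every $s$ and all small $\varepsilon$,
$$\limsup_{t\to\infty}\ \sup_{\|f_0-\mu\|_{H^s_\nu}\le\varepsilon}\|E(t)\|_{L^2}\ge c_s\varepsilon .$$
**The answer to the Question is therefore no, for every $s$.**

The trace inequality gives $\|E(t)\|_{L^2}\lesssim t^{-s'}\|F(t)-\mu\|_{H^{s'}_\nu}$. So the profiles issuing from a Sobolev ball are not uniformly bounded in $H^{s'}_\nu$ for any $s'>0$.

**Theorem 2.** *Let $\alpha$ be holomorphic in a sector $\{|t|>t_0,\ |\arg t|<\vartheta\}$, with $|\alpha(t)|\lesssim(|t|\log|t|)^{-2}$ there. For every small $\varepsilon$ there are states, arbitrarily close to $g_\varepsilon$ in $\mathcal G^{c\varepsilon^{1/3},1/3}$, whose solutions satisfy*
$$E_1(t)=\alpha(t)\quad\text{for all sufficiently large }t .$$

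Thus every neighbourhood of $\mu$ in every $\mathcal G^{\lambda,\gamma}$ with $\gamma<1/3$ contains a state with $\|E(t)\|_{L^2}\ge(t\log t)^{-2}$ for all large $t$. Its profile diverges in $H^s_\nu$ for every $s>2$.

Both theorems extend to $\mathbb T^d\times\mathbb R^d$ near the Maxwellian, by multiplying by a Maxwellian in the other velocities. Our perturbations have polynomial velocity tails of arbitrarily high order. We do not decide whether the field of a *single* small smooth perturbation can fail to tend to zero.

### The idea

We use the mechanism of Galkowski [5]. A spectrally stable operator can have quasimodes with exponentially small error, obtained by truncating a factorially divergent expansion at its smallest term. Exponentially small data can then reach macroscopic size while being transported through an amplifying region.

Here the transport is in the mode number $k$. The echo chain of [1, 10] is modelled by
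$$\rho_k=\varepsilon\xi(k+1)^{-3}\rho_{k+1}.$$
The weighted shift on the right has spectrum $\{0\}$. Put $\hbar=(\varepsilon\xi)^{-1/3}$. The sequence $\rho_k=k!^3\hbar^{3k}$, truncated at $k\approx1/\hbar$, is nevertheless a quasimode for the eigenvalue $1$ with error $O(e^{-c/\hbar})$.

As in [5], evolution estimates are too weak to follow this quasimode to nonlinear size. We instead prescribe the late field and solve the chain backwards. We then absorb the exponentially small error *into the initial datum*. No stability estimate is needed.

Prescribing the field and solving for the distribution goes back to [3]. The use of a freely streaming wave as amplifier comes from [1, 12].

## 2. Background and norms

### The background

Let $n=2\nu+2$ and
$$\beta(\zeta)=\frac{\zeta^{n-1}e^{-\zeta}}{(n-1)!}\mathbf 1_{\zeta>0},\qquad\text{so that}\qquad(1+\partial)^n\beta=\delta_0 .$$

Choose $\mu_1$, the convolution of a Gaussian with a compactly supported probability density, such that $\|\mu_1-\mu\|_{\mathcal G^{\lambda_0,1/3}}\le\varepsilon$. To obtain it, first convolve $\mu$ with a narrow Gaussian, and then truncate and renormalize $\mu$ inside the convolution. Set
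$$G=\Big(1-\varepsilon\int\langle v\rangle^{-n}dv\Big)\mu_1+\varepsilon\langle v\rangle^{-n}+\frac\varepsilon\pi\operatorname{Re}\frac{e^{ix}}{(1+iv)^n},\qquad g_\varepsilon(x,v)=G(x-2v,v).$$
Then $G\ge\frac\varepsilon2\langle v\rangle^{-n}$ and $\|g_\varepsilon-\mu\|_{\mathcal G^{\lambda_0,1/3}}\le C\varepsilon$.

Moreover $\hat G(\mp1,\zeta)=\varepsilon\beta(\pm\zeta)$. Hence $\hat G(k,kt)=0$ for $k\ne0$ and $t\ge0$, and $G(x-tv,v)$ solves (1)–(2) with $E=0$.

Let $Du=\partial_\xi(\xi u)$. On each half-line, $\hat G(p,\cdot)$ extends holomorphically to a sector. Cauchy's estimates in a narrow sector give
$$\int e^{|\zeta|/2}|D^j\hat G(p,\zeta)|\,d\zeta\le C_\varepsilon C^jj!.\tag{3}$$

We shall construct solutions for $t\ge2$ and translate time at the end. The shear $x\mapsto x-2v$ maps $\mathcal G^{\lambda,\gamma}$ boundedly into $\mathcal G^{\lambda/3,\gamma}$.

### Cutoffs

Fix a nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$, and $|\chi^{(j)}|\le C^{j+1}j!^{5/4}$.

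Let $q$ have Fourier transform $1-\chi(|\cdot|)$. Then $\int q=1$, all higher moments of $q$ vanish, and
$$|\partial^jq(\zeta)|\le C^{j+1}e^{-c|\zeta|^{4/5}}.$$
For $V\ge1$ put $q_V=Vq(V\cdot)$.

### Norms

All functions on $\mathbb Z\times\mathbb R$ satisfy $u(-k,-\xi)=\overline{u(k,\xi)}$. Formulas given for $k\ge1$ are extended by this symmetry.

Let $0\le r\le r_0$, where $r_0$ is a small constant. Let $m$ be an even weight with
$$1\le m(\xi)\le e^{2\sqrt{|\xi|}},\qquad m(\xi+\xi')\le m(\xi)m(\xi').$$
For $0\le b\le3$ define the Banach norm
$$\|u\|_b=\sum_{j\ge0}\frac{r^j}{j!^{5/4}}\sum_ke^{b|k|}\int m(\xi)\,|D^ju(k,\xi)|\,d\xi .$$
All estimates in these norms are uniform in $r$ and $m$. We use three elementary facts.

**(N1)** We have $D^j=\sum_{i\le j}c_{ji}\xi^i\partial^i$ with $0\le c_{ji}\le C^jj!/i!$, since the $c_{ji}$ are Stirling numbers. The same holds for $(\xi\partial)^j$. Hence bounds $AB^ii!^{5/4}$ on $\xi^i\partial^iu$, with $B\ge1$, give bounds $A(CB)^jj!^{5/4}$ on $D^ju$.

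**(N2)** We have $D(gu)=gDu+(\xi\partial g)u$. So multiplication by $\chi(\xi/\Xi)$ or by $1-\chi(|\xi|)$ is bounded, uniformly in $\Xi$. So is multiplication by $\Xi/\xi$ on functions supported in $|\xi|\ge\Xi$.

**(N3)** Consider a convolution of $u_0,\dots,u_N$ on $\mathbb Z\times\mathbb R$, weighted by a multiplier $M$ that is positively homogeneous of degree zero in the continuous variables. It commutes with the dilations $u\mapsto\lambda u(k,\lambda\xi)$. Their generator $D$ therefore acts on it by Leibniz's rule. Also
$$\frac1{j!^{5/4}}\,\frac{j!}{j_0!\cdots j_N!}\le\prod_i\frac1{j_i!^{5/4}}\qquad\Big(j=\sum j_i\Big).$$
Consequently, if $e^{b|k|}|M|\le A\prod e^{b_i|k_i|}$ on the supports, the result has $\|\cdot\|_b$-norm at most $A\prod\|u_i\|_{b_i}$. By (3), an extra factor $e^{|\zeta|/4}$ in $M$ is allowed when $u_0=\hat G(p,\zeta)$, with $C_\varepsilon$ in place of $\|u_0\|_{b_0}$.

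In particular, convolution in $\xi$ with $\beta$ is bounded. For $i\le n$, convolution with $\partial^iq_V$ has norm at most $CV^i$.

## 3. The density generated by a given field

Define the *critical time* by $\tau(k,\xi)=\xi/k$ for $k\ne0$, and $\tau(0,\xi)=0$. Let $T\ge8$ and $\Theta\ge1$ be parameters, and put $T_\ell=T+\Theta\ell^2$.

A *field* is a function $a(\ell,\xi)$ supported where $\tau(\ell,\xi)\ge T_\ell$. It encodes the electric field
$$E_\ell(s)=\frac{|\ell|}{s}\,a(\ell,\ell s).$$
Thus $sE_\ell(s)\,ds$ corresponds to $a(\ell,\xi)\,d\xi$ under $\xi=\ell s$. Equation (2) requires $\rho_k(t)=(La)(k,kt)$, where
$$La=i\sigma\frac{|k|^3}{\xi}\,a,\qquad \|La\|_b\le\frac C\Theta\|a\|_b\quad\text{by (N2)}.\tag{4}$$

For given $E$, equation (1) is linear:
$$\partial_t\hat F(t,k,\xi)=-i(\xi-kt)\sum_\ell E_\ell(t)\,\hat F(t,k-\ell,\xi-\ell t).$$
We say that the wave $(p,\zeta)$ is *launched at time* $\tau$ if its profile at that time is $e^{i(px+\zeta v)}$. Take a superposition of such waves with amplitude $\Phi(p,\zeta)/2\pi$. Iterating Duhamel's formula expresses $\hat F(t,k,\xi)-\Phi(k,\xi)$ as
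$$\sum_{N\ge1}\ \sum_{p+\ell_1+\dots+\ell_N=k}\int M_N\,\Phi(p,\zeta)\prod_{j=1}^Na(\ell_j,\xi_j)\,d\xi_j,\qquad\zeta=\xi-\sum_j\xi_j .\tag{5}$$
Here $s_j=\xi_j/\ell_j$, and
$$M_N=\frac{(\mp i)^N}{N!}\prod_{j=1}^N\frac{d(s_j)}{s_j}\,\mathbf 1\{s_j\text{ between }\tau\text{ and }t\},$$
$$d(s)=\zeta-ps+\sum_{s_j\text{ between }\tau\text{ and }s}\ell_j(s_j-s).$$
The upper sign applies when $t>\tau$. We justify this expansion in Section 4. For now we use it to define three operators.

A *seed* is a function $\phi(p,\zeta)$ supported in $\zeta/p\ge1$ for $p\neq0$, and in $|\zeta|\le2$ for $p=0$. Evaluate (5) at $t=\tau(k,\xi)$, and set it to zero if this time is negative. We denote the result by

- $W^0(a)$, when $\Phi=\hat G$ and all waves are launched at time $0$;
- $W^+(a)\phi+W^-(a)\phi$, when $\Phi=\phi$ and each wave is launched at its own critical time. The operator $W^+$ collects the terms with $t>\tau$, and $W^-$ those with $t<\tau$.

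The outputs of $W^0$ and $W^+$ are supported where $\tau(k,\xi)\ge T$. Put
$$\omega(k,\xi)=\chi(\xi/k)\quad(k\ne0),\qquad\omega(0,\xi)=1-\chi(|\xi|).$$
Then $\omega W^-(a)\phi$ is a seed. Finally, define the *echo operator*
$$(Ka)(k,\cdot)=-i\varepsilon\,\beta*a(k+1,\cdot),\qquad k\ge1 .$$

**Lemma 3.** *Let $1\le b\le3$, and consider fields with $\|a\|_b\le1/2$.*

*(i) We have*
$$\|W^+(a)\phi\|_b+\|\omega W^-(a)\phi\|_{b-1}\le C\|a\|_b\|\phi\|_0 .$$
*Both terms are Lipschitz in $a$ with constant $C\|\phi\|_0$.*

*(ii) For $k\ge1$,*
$$W^0(a)=Ka+\varepsilon\beta*\mathcal N(a)+\mathcal R(a),$$
*where $\mathcal N(0)=\mathcal R(0)=0$ and*
$$\|\mathcal N(a)-\mathcal N(a')\|_b\le C(\|a\|_b+\|a'\|_b)\|a-a'\|_b,\qquad\|\mathcal R(a)-\mathcal R(a')\|_b\le\frac{C_\varepsilon}T\|a-a'\|_b .$$

*Proof.* Under dilation of $(\zeta,\xi_1,\dots,\xi_N)$, the quantities $\tau,t,s_j,d(s_j)$ all scale linearly. So $M_N$ is homogeneous of degree zero. By (N2) and (N3), it suffices to bound the multipliers uniformly in $N$ and then sum the power series.

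Let $\Lambda=\sum|\ell_j|$. The function $d$ is continuous and piecewise linear between $\tau$ and $t$. Its slope jumps by $\pm\ell_j$ at $s_j$ and equals $-k$ next to $t$. Its end values are
$$d(t)=\xi-kt,\qquad z:=d(\tau)=\zeta-p\tau .$$

*Forward terms.* Here $k\ne0$ and $d(t)=0$. Therefore $z=k(t-\tau)-\sum\ell_j(s_j-\tau)$. With $\Delta=\Lambda-|k|$, this gives
$$\sum_j|\ell_j|(t-s_j)\le\Delta(t-\tau)+|z|.\tag{6}$$
The Dirichlet Green function $\Gamma$ of $-\partial_s^2$ on $[\tau,t]$ satisfies
$$0\le\Gamma(s,s')\le\frac{(s-\tau)(t-s')}{t-\tau},\qquad d(s)=z\,\frac{t-s}{t-\tau}+\sum_j\ell_j\Gamma(s,s_j).$$
Together with (6), this yields
$$|d(s)|\le|z|+\Delta(s-\tau),\qquad\text{so}\qquad\frac{|d(s_j)|}{s_j}\le\frac{|z|}T+\Delta_+ .\tag{7}$$

We always have $\Delta\ge-1$. Indeed, either $|p|\le1$, or $z=0$ and (6) applies. Since $y^N/N!\le e^y$, we get
$$e^{b|k|}|M_N|\le e^{b|k|+\Delta_++|z|/T}\le e^3e^{|z|/T}e^{b\Lambda}.\tag{8}$$
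For seeds $|z|\le2$. This proves (i) for $W^+$.

*Backward terms.* Here $z=0$. If $k\ne0$, then $d$ vanishes at both ends, so its slope vanishes or changes sign. If $k=0$, its slope vanishes next to $t$. In both cases $|d'|\le\Lambda$, and in particular $|k|\le\Lambda$.

On the support of $\omega$ we have $|d(t)|\le2$, so $|d(s_j)|/s_j\le1+\Lambda$. Thus
$$e^{(b-1)|k|}|M_N|\le e^{1+b\Lambda}.\tag{9}$$
This proves (i) for $W^-$.

*Proof of (ii).* Now $\tau=0$ and $z=\zeta$. Fix $p$ and all $(\ell_j,\xi_j)$, and regard $M_N$ as a function of $\zeta$.

Let $s_*=\max s_j$. The indicator in $M_N$ is the condition $s_*<t$, which is equivalent to $d(s_*)=k(t-s_*)>0$. Its only effect is to replace the factor $d(s_*)$ by its positive part. So $M_N$ is locally Lipschitz in $\zeta$.

Since $\partial_\zeta d=1$, estimate (7) gives $|\partial_\zeta M_N|\le T^{-1}e^{|\zeta|/T+\Delta_+}$. Hence
$$\big|M_N-M_N|_{\zeta=0}\big|\le\frac{|\zeta|}Te^{|\zeta|/T+\Delta_+}.$$
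This difference is homogeneous of degree zero. It defines $\mathcal R$, and the stated bound follows as in (8).

The frozen multipliers $M_N|_{\zeta=0}$ contribute $\sum_p\hat G(p,\cdot)*\mathcal N_p(a)$. Here each $\mathcal N_p$ is a power series in $a$ whose multipliers obey (8) with $z=0$.

For $p=0$, the function $d$ vanishes at the earliest $s_j$, so $\mathcal N_0=0$. For $N=1$ we have $d(s_1)=-ps_1$, which is positive only when $p=-1$. In that case $M_1=-i$ and $\ell_1=k+1$, which gives $Ka$.

Finally, $\beta(-\cdot)=\beta*\varpi$, where $\varpi=(1+\partial)^n[\beta(-\cdot)]$. This is a multiple of $\delta_0$ plus a polynomial times $e^\zeta\mathbf 1_{\zeta<0}$, so convolution with $\varpi$ is bounded. Take $\mathcal N$ to be the part of $\mathcal N_{-1}+\varpi*\mathcal N_1$ of degree at least two. ∎

## 4. From seeds to initial data

We shall solve
$$\phi+W^+(a)\phi+\omega W^-(a)\phi+W^0(a)=La+\psi,\tag{10}$$
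where $\psi$ is a prescribed continuous function supported on $k=\pm1$. For a nondecreasing weight $w\geq1$ put
$$[\phi]_w=\sum_{p\ne0}e^{|p|}\int w(\zeta/p)\,|\phi(p,\zeta)|\,d\zeta .$$

**Proposition 4.** *Let $r>0$. Suppose that a field $a$ and a seed $\phi$ satisfy (10) and*
$$\|a\|_3\le\tfrac12,\qquad\|\phi\|_2\le1/r,\qquad[\phi]_w\le1,$$
*where $w(t)=\exp((t/A)^\theta)$ with $A\ge1$ and $0<\theta\le\frac12$.*

*Then there is a real Schwartz function $h$ of integral zero such that the solution of the linear equation (1) with $f(0)=G+h$ satisfies*
$$\rho_k(t)=i\sigma kE_k(t)+\psi(k,kt)\qquad(k\ne0,\ t\ge2).\tag{11}$$
*With $\gamma=\theta/(1+\theta)$ and $\lambda=c_\theta A^{-\gamma}$,*
$$\|\langle v\rangle^nh\|_{L^\infty}+\|h\|_{\mathcal G^{\lambda,\gamma}}\le C'r^{-C'}[\phi]_w^{1/2}.\tag{12}$$
*Here $c_\theta$ depends only on $\theta,\nu$, and $C'$ only on $A,\theta,\nu$.*

*Proof.* Write $O_*$ for a bound of the form on the right of (12). Its constants may also depend on the orders of differentiation and decay involved.

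Let $X(s)=X(s;x,v)$ solve $\ddot X=E(s,X)$ with $X(0)=x$ and $\dot X(0)=v$. Define
$$S(\tau,x)=\frac1{2\pi}\sum_{p\ne0}|p|\,\phi(p,p\tau)e^{ipx},\qquad H(x,v)=\int_1^\infty S(\tau,X(\tau))\,d\tau .$$
A wave with $p\ne0$, launched at its critical time $\tau$, equals $e^{ipX(\tau)}$ at time $0$. So the superposition defined by $\phi$ has initial value
$$h=H+h_0(v),\qquad \hat h_0=\phi(0,\cdot).$$

*Step 1: validity of (5).* The identity $\xi^j\partial^j=(D-1)\cdots(D-j)$ shows that $a$ and the nonzero modes of $\phi$ are smooth and bounded. It also shows that every derivative of $E$ and $S$ is bounded by a constant times a power of $1/r$.

For a single wave propagated forward, $|d(s_j)|/s_j\le|\zeta|+|p|+\Lambda$. Since $\|a\|_2<1$, its Duhamel series converges absolutely, together with its first derivatives. The series therefore represents the solution.

The backward formula follows by transposition, because the flow preserves area. One pairs the wave with a test function having compactly supported smooth Fourier transform, and propagates that test function forward.

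Now fix $t\geq0$ and $k$, and let $\xi$ range over a bounded set. Since $|d'|\le|k|+\Lambda$, in both time directions
$$|d(s)|\le|z|+|\xi-kt|+(|k|+\Lambda)s .$$
By dominated convergence, (5) converges absolutely and is continuous in $\xi$ whenever $\Phi$ is continuous and $e^{|z|/T}\Phi$ is bounded. This covers $\hat G$ and the nonzero modes of $\phi$.

The $k=0$ component of (10) reads
$$\phi(0,\cdot)=-\omega(0,\cdot)\,\hat H(0,\cdot).$$
So $\phi(0,\cdot)$ is also bounded and continuous, and (5) holds for all the superpositions we use. Moreover, with $\bar H$ the $x$-average of $H$,
$$h=H-q*\bar H .\tag{13}$$

*Step 2: derivatives of $h$.* Let $\kappa(s)=\sup_{|\operatorname{Im}x|\le1}|\partial_xE(s,x)|$. Then $\int s\kappa\,ds\le\|a\|_3\le\frac12$, and $\kappa=0$ for $s\le1$.

For complex $(x,v)$, the function $Y=\operatorname{Im}X$ satisfies $|\ddot Y|\le\kappa|Y|$ as long as $|Y|\le1$. Integrating twice gives, on that interval,
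$$|Y(s)|\le2\big(|\operatorname{Im}x|+|\operatorname{Im}v|\big)\max(s,1).$$
So $X(\tau)$ is holomorphic for $|\operatorname{Im}x|,|\operatorname{Im}v|<1/(4\tau)$, and $|\operatorname{Im}X(\tau)|<1$ there.

We also have
$$\int w(\tau)\sup_{|\operatorname{Im}x|\le1}|S|\,d\tau\le[\phi]_w,\qquad \tau^j\le A^j(j/\theta)^{j/\theta}w(\tau).$$
Cauchy's estimates and (13) now give, for every derivative $\partial^j$ of order $j$,
$$\|\partial^jh\|_\infty\le C(C_\theta A)^jj!^{1/\gamma}[\phi]_w .\tag{14}$$

*Step 3: decay in $v$.* On $I\times\mathbb T$, with $I$ a unit time interval, we have the interpolation inequality
$$\|\partial^jS\|_\infty\le C_j\|S\|_{L^1}^{1/2}\|S\|_{C^{2j+2}}^{1/2}.$$
Hence every derivative of $S$ is $O_*\tau^{-M}$ for every $M$. Call a function $g(\tau,x)$ *good* if it has this property and vanishes for $\tau\le1$.

For $|v|\ge2$ we have $|\dot X-v|\le1$. Put
$$I_j[g]=\int_0^\infty g(\tau,X)\dot X^{-j}d\tau .$$
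Write a good $g$ as $\bar g(\tau)+\partial_xg_1$, with $g_1$ of mean zero, and let $g_2(\tau)=\int_\tau^\infty\bar g$. Integrating the derivative of $g_1(\tau,X)\dot X^{-j-1}-g_2(\tau)\dot X^{-j}$ gives
$$I_j[g]=g_2(0)v^{-j}-I_{j+1}[\partial_\tau g_1+jg_2E]+(j+1)I_{j+2}[g_1E].$$
The new integrands are good. Starting from $H=I_0[S]$ and iterating, we obtain for every $N$
$$H=\sum_{j<N}c_jv^{-j}+O_*|v|^{-N}\qquad(|v|\ge2).$$
The coefficients $c_j=O_*$ do not depend on $x$.

Convolution with $q$ preserves this expansion, by Taylor's formula and the vanishing moments of $q$. The expansion therefore cancels in (13), and
$$|h|\le O_*\langle v\rangle^{-N}\quad\text{for every }N.\tag{15}$$

*Step 4: conclusion.* By (14), (15) and interpolation, $h$ is Schwartz. Its integral vanishes, because (13) gives $\hat h(0,\xi)=0$ near $\xi=0$.

For $i\le\nu$, integration by parts gives
$$\|\partial^j(v^ih)\|_{L^2}^2\le C^{j+1}\|\langle v\rangle^{2\nu}h\|_{L^1}\max_{j'\le2j}\|\partial^{j'}h\|_\infty .$$
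Hence $\|\partial^j(v^ih)\|_{L^2}\le O_*(C_\theta A)^jj!^{1/\gamma}$, where $O_*$ is independent of $j$. Plancherel's theorem and summation in $j$ give (12).

Finally, $F(t)$ is integrable, so $\hat F(t,k,\cdot)$ is continuous. By Step 1 we may evaluate (5) at $\xi=kt$. This yields
$$\rho_k(t)=\big(\hat G+W^0(a)+\phi+W^+(a)\phi+W^-(a)\phi\big)(k,kt).$$
For $t\ge2$ we have $\hat G(k,kt)=0$ and $\omega(k,kt)=1$. So (10) gives (11). ∎

Since $E=0$ for $t\le2$, this solution satisfies
$$f(2,x,v)=g_\varepsilon(x,v)+h(x-2v,v).$$
It is a state whenever the right side of (12) is at most $\varepsilon/4$.

## 5. Inverting the echo operator

Let $u$ be supported where $\tau(k,\xi)\ge T$. Define a field $Pu$, with vanishing modes $0$ and $\pm1$, by
$$(Pu)(k+1,\xi)=\frac i\varepsilon\,\chi\Big(\frac{\xi}{(k+1)T_{k+1}}\Big)\,\big((1+\partial)^nq_V*u(k,\cdot)\big)(\xi),\qquad k\ge1 .$$
The same formula defines $P$ without the support condition. Put $Q=I-KP$. Then $Qu$ is again supported where $\tau(k,\xi)\ge T$.

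By (N2), (N3) and $(1+\partial)^n\beta=\delta_0$,
$$\|Pu\|_3\le\frac{CV^n}\varepsilon\|u\|_3,\qquad\|P(\varepsilon\beta*g)\|_3\le C\|g\|_3,\qquad\|Qu\|_3\le CV^n\|u\|_3 .\tag{16}$$

Writing $\chi=1-(1-\chi)$, we find
$$(Qu)(k,\cdot)=(u-q_V*u)(k,\cdot)+\beta*g_k .\tag{17}$$
Here $g_k$ is supported in $\xi\le\Xi_k:=2(k+1)T_{k+1}$, and $\|g_k\|_{L^1}\le CV^n\|u(k,\cdot)\|_{L^1}$.

The second term in (17) is the error from truncating the echo chain. The first is controlled by truncating a Taylor series at its smallest term.

**Lemma 5.** *For $r,\Xi>0$,*
$$\sum_{k\ge1}e^{3k}\int_\Xi^{2\Xi}|u-q_V*u|\,d\xi\le Ce^{-c(rV\Xi)^{2/3}}\|u\|_3 .$$

*Proof.* Fix $k$ and let $U=\sum_jr^jj!^{-5/4}\|D^ju(k,\cdot)\|_{L^1}$. From $\xi^j\partial^j=(D-1)\cdots(D-j)$ we get
$$\|\xi^j\partial^ju\|_{L^1}\le(2j^{5/4}/r)^jU .$$
So, for $J\geq1$ and $j\le J$,
$$\frac1{j!}\|\partial^ju\|_{L^1(\xi\ge\Xi/2)}\le y^jU,\qquad y=\frac{4eJ^{1/4}}{r\Xi}.$$

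We claim that
$$\Big\|u(\xi-\zeta)-\sum_{j<J}\frac{(-\zeta)^j}{j!}\partial^ju(\xi)\Big\|_{L^1([\Xi,2\Xi],\,d\xi)}\le2(y|\zeta|)^JU .$$
For $|\zeta|\le\Xi/2$ this follows from the integral form of the remainder. For $|\zeta|>\Xi/2$ it follows by estimating each term separately, since then $y|\zeta|\ge2$.

Integrate against $q_V(\zeta)$. The terms with $1\le j<J$ vanish, and $\int|q_V||\zeta|^Jd\zeta\le(CJ^{5/4}/V)^J$. Hence
$$\int_\Xi^{2\Xi}|u-q_V*u|\,d\xi\le2\Big(\frac{CJ^{3/2}}{rV\Xi}\Big)^JU .$$
Choose $J$ to be the integer part of a small multiple of $(rV\Xi)^{2/3}$. If this integer is zero, the lemma follows from Young's inequality. ∎

## 6. Proof of Theorem 1

Fix $\varepsilon$, and let $\eta=t_*+2$ be large. Choose
$$\theta=\frac1{80n},\qquad V=\eta^{4\theta},\qquad T=\Theta=\eta^{1/10},\qquad r=\frac{r_0}\eta,$$
$$m_0(\xi)=e^{\sqrt{|\xi|/\eta}},\qquad m(\xi)=m_0(\xi)\,e^{\sqrt{\operatorname{dist}(\xi,\eta\mathbb Z)}}.$$
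Note that $V^n=\eta^{1/20}$.

Let $\Pi$ be supported on $k=\pm1$, with $\Pi(1,\xi)=\chi'(\xi-\eta)$. By (N1), $\|\Pi\|_3\le C$. The echo we aim for is
$$\psi=c_0\varepsilon\,\beta*\Pi,$$
where $c_0$ is a small constant independent of $\varepsilon$ and $\eta$. It satisfies
$$\psi(1,t)=0\quad(t\le\eta),\qquad\psi(1,\eta+3)\ge c\varepsilon .\tag{18}$$

*Step 1: the field.* Define
$$U(a)=\psi+La+Ka-W^0(a)=\varepsilon\beta*\big(c_0\Pi-\mathcal N(a)\big)+La-\mathcal R(a).$$
The first expression shows that $U(a)$ is supported where $\tau(k,\xi)\ge T$.

By (4), (16) and Lemma 3(ii), the map $a\mapsto PU(a)$ has Lipschitz constant at most $C\delta+C_\varepsilon\eta^{-1/20}$ on the ball $\|a\|_3\le\delta$ of fields. Also $\|PU(0)\|_3\le Cc_0$. For small $c_0$ and large $\eta$ it therefore has a fixed point with $\|a\|_3\le Cc_0$.

Put $u=U(a)$. Then $a=Pu$, $\|u\|_3\le C$, and
$$W^0(a)=La+\psi-Qu .\tag{19}$$

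*Step 2: the error is exponentially small.* Let $\|\cdot\|'$ denote the norm $\|\cdot\|_1$ formed with $r=0$ and the weight $m_0$. We estimate $\|Qu\|'$ on three regions of $\{k\ge1,\ \xi\ge T\}$.

- If $k\ge\eta^{1/10}$, the weight $e^{3k}$ in (16) gives the bound $CV^ne^{-2\eta^{1/10}}$.
- If $T\le\xi\le\eta/2$, then $m/m_0\ge e^{\sqrt T}$. This gives the bound $CV^ne^{-\eta^{1/20}}$.
- If $k<\eta^{1/10}$ and $\xi>\eta/2$, we use (17). Here $\Xi_k\le C\eta^{2/5}\le\eta/4$, so $\beta*g_k$ contributes at most $CV^ne^{-\eta/8}$. Lemma 5 with $\Xi=2^{i-1}\eta$ bounds the other term by
$$C\sum_{i\ge0}\exp\big(2^{i/2}-c(2^iV)^{2/3}\big)\le Ce^{-c'V^{2/3}}.$$

Since $V^{2/3}=\eta^{8\theta/3}$, we conclude that $\|Qu\|'\le e^{-\eta^{2\theta}}$ for large $\eta$.

*Step 3: the initial datum.* By Lemma 3(i), for small $c_0$ the operator $W^+(a)+\omega W^-(a)$ has norm at most $\frac12$ on seeds, both for $\|\cdot\|_2$ and for $\|\cdot\|'$. Define
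$$\phi=\big(I+W^+(a)+\omega W^-(a)\big)^{-1}Qu .$$
By (19), equation (10) holds. Moreover
$$\|\phi\|_2\le CV^n\le1/r,\qquad\|\phi\|'\le2e^{-\eta^{2\theta}}.$$

Take $w(t)=e^{t^\theta}$. Distinguishing $\xi\le\eta^{3/2}$ from $\xi>\eta^{3/2}$, we see that $\xi^\theta\le\sqrt{\xi/\eta}+\eta^{3\theta/2}$. Hence
$$[\phi]_w\le2\exp\big(\eta^{3\theta/2}-\eta^{2\theta}\big).$$

Proposition 4 applies with $A=1$. For large $\eta$, the right side of (12) is at most $e^{-\eta^\theta}$. Thus $f_0=f(2)$ is a state. It satisfies the first inequality of the theorem with $\gamma_0=\theta/2$.

*Step 4: the echo.* Let $(f^*,E^*)$ be the solution of (1)–(2) with $f^*(2)=f_0$. By (11) and (18), $f$ solves (1)–(2) on $[2,\eta]$. So $f^*(\eta)=f(\eta)$.

Let $Z$ be the first Fourier coefficient of the density obtained by streaming $f(\eta)$ freely for time $3$. Let $f'$ be any solution of (1) with $f'(\eta)=f(\eta)$, with field $E'$ and density $\rho'$. During $[\eta,\eta+3]$ its characteristics deviate from straight lines by at most $3\int|E'(s,X(s))|\,ds$. Since $f'\ge0$,
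$$|\rho_1'(\eta+3)-Z|\le\frac3{2\pi}\int_\eta^{\eta+3}\!\!\int_{\mathbb T}\rho'|E'|\,dx\,dt .\tag{20}$$

First apply (20) to $f$. The formula $a=Pu$ gives $\|E(t)\|_\infty\le C_\varepsilon V^{n+1}/t$. This tends to zero as $\eta\to\infty$, uniformly for $t\ge\eta$. So (11), (18) and (20) give $|Z|\ge c\varepsilon$ for large $\eta$.

Next apply (20) to $f^*$. By (2),
$$\int\rho^*|E^*|\,dx=\int(1+\sigma\partial_xE^*)|E^*|\,dx=\|E^*\|_{L^1},\qquad|\rho_1^*|=|E_1^*|\le\|E^*\|_{L^1}.$$
Therefore
$$c\varepsilon\le|Z|\le C\max_{\eta\le t\le\eta+3}\|E^*(t)\|_{L^2}.$$
Translating time by $2$ completes the proof. ∎

## 7. Proof of Theorem 2

Take $V=1$, $r=r_0$, $m=1$ and $\psi=0$. By (4) and (16), we can choose $\Theta=C/\varepsilon$ so that $\|LP\|\le\frac14$. Then choose $T$ so large that the Lipschitz constant of $\mathcal R$, multiplied by $\|P\|$, is at most $\frac14$.

For large $T'$, let $a^0$ be the field supported on $k=\pm1$ with
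$$a^0(1,t)=t\,\alpha(t-2)\,\chi(t/T').$$
Cauchy's estimates and (N2) give $\|a^0\|_3=O(1/\log T')$. Note that $Ka^0=0$.

We solve the system
$$\begin{aligned}a&=a^0+Pu,\\ \phi&=\big(I+\omega W^-(a)\big)^{-1}Qu,\\ u&=La-\mathcal R(a)-\varepsilon\beta*\mathcal N(a)-W^+(a)\phi .\end{aligned}\tag{21}$$
For small $\|a^0\|_3$ and $\|u\|_3$, Lemma 3(i) shows that the first two lines define a seed $\phi$. It is Lipschitz in $u$ and satisfies $\|\phi\|_2\le C\|u\|_3$.

The right side of the third line equals $La+Ka-W^0(a)-W^+(a)\phi$, so it is supported where $\tau(k,\xi)\ge T$. Its first two terms together have Lipschitz constant at most $\frac12$ in $u$. The other two have Lipschitz constant at most $C_\varepsilon(\|a^0\|_3+\delta)$ on the ball $\|u\|_3\le\delta$. For large $T'$, the contraction principle gives a solution with
$$\|u\|_3+\|a\|_3+\|\phi\|_2\le C_\varepsilon\|a^0\|_3 .$$

Since $Ka=KPu=u-Qu$, the last two lines of (21) give (10). Since $Pu$ has no modes $\pm1$,
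$$E_1(t)=\alpha(t-2)\qquad(t\ge2T').$$

It remains to estimate $[\phi]_w$ for $w(t)=e^{\sqrt{t/\Theta}}$. We first bound $[Qu]_w$ using (17).

By Lemma 5, the first term of (17) contributes at most
$$C\|u\|_3\sum_{i\ge0}\exp\big(2^{(i+1)/2}-c\,2^{2i/3}\big)\le C\|u\|_3 .$$
For the second term, note that $\Xi_k/k\le4T+4\Theta(k+1)^2$. So, for $\zeta\ge0$,
$$w\big((\Xi_k+\zeta)/k\big)\le C_\varepsilon e^{2k}e^{\sqrt\zeta}.$$
Since $\int e^{\sqrt\zeta}\beta\,d\zeta<\infty$, this term contributes at most $C_\varepsilon\|u\|_3$.

The operator $W^-$ involves only the nonzero modes of $\phi$, and it decreases critical times. As $w$ is nondecreasing, (9) gives
$$[\omega W^-(a)\phi]_w\le C\|a\|_2[\phi]_w .$$
Summing the Neumann series in (21), we obtain
$$[\phi]_w\le2[Qu]_w\le C_\varepsilon\|a^0\|_3\longrightarrow0\qquad(T'\to\infty).$$

Apply Proposition 4 with $\theta=\frac12$ and $A=\Theta$. Then $\gamma=\frac13$ and $\lambda=c\varepsilon^{1/3}$, and the right side of (12) tends to zero as $T'\to\infty$. By (11), $f$ solves (1)–(2) for all $t\ge2$. For large $T'$, $f(2)$ is a state as close to $g_\varepsilon$ as we wish in $\mathcal G^{\lambda/3,1/3}$. Translating time by $2$ completes the proof. ∎
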